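\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Area}{Area}
\newcommand{\R}{\mathbb{R}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Rico}{Ric^{\circ}}
\newtheorem{theoremin}{Theorem}
\newtheorem{remarkin}{Remark}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Space of Ricci flows without noncollapsing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Ricci flows with an upper bound on scalar curvature and no lower bound
on volume. In every dimension we prove that pseudolocality holds both forward and
backward in time. In dimension four we prove the $\epsilon$-regularity conjectured
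by Cheeger and Tian for such flows, with the optimal threshold $24\pi^2$. We apply
these estimates to the weak compactness of collapsing Ricci flows and to the long
time behavior of Ricci flows on four-manifolds.
\end{abstract}

\tableofcontents

\section{Introduction}

In \cite{CW}, Chen and Wang studied moduli spaces of Ricci flows under three
constraints: a bound on scalar curvature, a lower bound $\kappa$ on volume ratios,
and a bound on the energy $\int|Rm|^{m/2}$. Their compactness theorem rests on
$\epsilon$-regularity and on backward pseudolocality, and they asked which
conditions guarantee the latter. Later work removed the energy bound
\cite{BZ,Ba18,CW2}, and then the scalar curvature bound \cite{Ba20b}, at the price
of larger singular sets. All of these works keep a noncollapsing hypothesis. At a
finite singular time, Perelman's theorem supplies it. It fails on the thin part of
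an immortal solution, for Ricci-flat metrics on the $K3$ surface \cite{GW}, and
for the recently discovered positive Einstein metrics on large connected sums of
$S^2\times S^2$ \cite{Oz,LS,BL,CS}. The purpose of this paper is to do without it.

Fix $\sigma\geq0$. Let $\mathscr M(m,\sigma)$ be the space of all
$\{(X^m,g(t)),\,-1\leq t\leq0\}$, with $X$ closed and connected, such that
\begin{itemize}
\item $\frac{\partial}{\partial t}g=-2Ric$,
\item $R\leq\sigma$ on $X\times[-1,0]$.
\end{itemize}
A time-dependent rescaling brings the normalized flows of \cite{CW} into this form.

\begin{theoremin}\label{thm:compact}
Let $(X_i,g_i(t))\in\mathscr M(m,\sigma)$ and $x_i\in X_i$. A subsequence of
$(X_i,x_i,g_i(0))$ converges in the pointed Gromov--Hausdorff topology to a proper
length space $\hat X$ of Hausdorff dimension at most $m$. Moreover, the following
hold at time $0$.
\begin{enumerate}
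\item Suppose $\sup_i\Vol(B(x_i,1))^{-1}\int_{B(x_i,D)}|Rm|^{m/2}<\infty$ for every
$D$. Then the curvature and all its derivatives are locally uniformly bounded away
from a locally finite set $S\subset\hat X$.
\item Suppose $m=4$ and $\int_{X_i}|Rm|^2\leq E$. Then the same conclusion holds,
$S$ has at most $E/(24\pi^2)$ points, and $\hat X\setminus S$ is a smooth
Riemannian orbifold of dimension at most four. Such a bound $E$ exists whenever
$\chi(X_i)$ and $\Vol(X_i)$ are bounded from above.
\end{enumerate}
\end{theoremin}

The history of Einstein metrics suggests this result. The noncollapsed theory of
\cite{An89,BKN,Ti}, which was the model for \cite{CW}, was extended to collapsing
four-manifolds by Cheeger and Tian \cite{CT}. They showed that small energy on a
ball bounds the curvature, however small the volume of the ball is, and they
conjectured an analogue for the Ricci flow. The case of shrinking solitons was
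settled in \cite{GJ,Hu}. For flows, Ge and Jiang \cite{GJ} reduced the conjecture
to a local backward pseudolocality estimate without volume assumption. They proved
global versions of both statements and left the local ones open.

We prove both local statements. In each, the scalar curvature is only assumed to
be bounded locally. For a Ricci flow on a closed manifold with time interval $I$,
call $(x_0,t_0,r)$ \emph{admissible} if $[t_0-2r^2,t_0]\subset I$ and
\[
R\leq r^{-2}\quad\text{on}\quad B_{t_0}(x_0,r)\times\big(I\cap[t_0-r^2,t_0+r^2]\big).
\]
One may always discard the times after $t_0$. Then this is a condition on the past
alone.

\begin{theoremin}\label{thm:pseudo}
There is $\delta=\delta(m)>0$ with the following property. If $(x_0,t_0,r)$ is
admissible and $|Rm|(\cdot,t_0)\leq r^{-2}$ on $B_{t_0}(x_0,r)$, then
\[
|Rm|\leq(\delta r)^{-2}\quad\text{on}\quad
B_{t_0}(x_0,\delta r)\times\big(I\cap[t_0-\delta^2r^2,t_0+\delta^2r^2]\big).
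\]
\end{theoremin}

\begin{theoremin}\label{thm:eps}
For every $E<24\pi^2$ there is $K=K(E)$ with the following property. If $m=4$,
$(x_0,t_0,r)$ is admissible, and
\[
\int_{B_{t_0}(x_0,r)}|Rm|^2\,d\mu_{t_0}\leq E,
\]
then $|Rm|(\cdot,t_0)\leq Kr^{-2}$ on $B_{t_0}(x_0,r/2)$.
\end{theoremin}

Here $|Rm|^2=R_{ijkl}R^{ijkl}$. The energy is measured at a single time, and
Theorem~\ref{thm:pseudo} spreads the conclusion to a parabolic neighborhood. The
statement is false for every $E>24\pi^2$; see Remark~\ref{rem:sharp}.

\begin{remarkin}
The earlier local pseudolocality theorems, forward \cite{Pe} and backward
\cite{CW,BZ,Ba20b}, assume a lower bound on volume or entropy. An example of
Topping (see \cite{Lu}) shows that this cannot simply be deleted from Perelman's
theorem. Theorem~\ref{thm:pseudo} says that an upper bound on $R$ can replace it.
A bound on $R$ is also necessary in Theorem~\ref{thm:eps}, since the product of any
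three-dimensional flow with a short circle has small energy.
\end{remarkin}

Next we turn to immortal solutions. Their thick part is described in
\cite{Ba20b}, and solutions with bounded curvature are studied in \cite{Ha,FZZ}. In
dimension four, the estimates above control the curvature on the thin part as well.

\begin{theoremin}\label{thm:long}
Let $\{(X^4,g(t)),\,0\leq t<\infty\}$ be a Ricci flow on a closed manifold, with
$R\leq\sigma/t$ for $t\geq1$. Then, as $t\to\infty$,
\[
\int_X\Big|Ric+\frac{g}{2t}\Big|^2d\mu_t\to0,\qquad
\int_X|Rm|^2d\mu_t\to32\pi^2\chi(X).
\]
For every large $t$ there is a set $S_t\subset X$ of at most $\frac43\chi(X)$
points such that
\[
|Rm|(x,t)\leq K\Big(\frac1t+\frac1{d_t(x,S_t)^2}\Big)\quad\text{for all }x\in X,
\]
where $K$ depends only on $\sigma$ and $\chi(X)$.
\end{theoremin}

So, at a definite distance from $S_t$, the metrics $g(t)/t$ either collapse with
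bounded curvature, in which case the theory of \cite{CFG} applies, or subconverge
smoothly to an Einstein metric with $Ric=-g/2$. If $\chi(X)=0$, then $S_t$ is empty
and the solution is of Type III.

\begin{remarkin}
It was recently shown that a closed flow with bounded scalar curvature extends past
any finite time in dimension four \cite{OA1}, and need not do so in high dimensions
\cite{OA2}. Those results concern one flow on a finite interval, which is
automatically noncollapsed. Our estimates are uniform over all flows, and we use
neither result. We make no claim about the structure of $\hat X$ at the points of
$S$.
\end{remarkin}

The proofs contain two new ingredients. First, pseudolocality is obtained by
minimizing a single function on spacetime,
\[
|Rm|^{-1/2}+\psi_++L|t-t_0|,
\]
where $\psi$ is a solution of the heat equation. At a minimum point the curvature
changes too slowly to balance the last term. The construction of $\psi$ follows two
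ideas of Bamler and Zhang \cite{BZ}: one bounds $\Delta\psi$ by the scalar
curvature, and one counts disjoint balls along a connected set. We compare the
volumes of these balls with each other, using the entropy estimates of
\cite{Ba20a}, instead of comparing them with $\kappa$. Second, we show that in
dimension four the deepest bubble never collapses, even if the energy is unbounded
(Theorem~\ref{thm:bubble}). The outline of that proof, by chopping, Gauss--Bonnet,
iteration and a cone at infinity, is due to Cheeger and Tian \cite{CT}. On the
deepest bubble, however, the integrality of the Euler characteristic replaces their
use of nilpotent structures. The same integrality leads to the optimal threshold.

Section 2 fixes notation and collects known results. Section 3 proves
Theorem~\ref{thm:pseudo} and the energy concentration that follows from it.
Section 4 studies refined sequences in dimension four. Section 5 deduces the other
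main theorems. Two elementary constructions are placed in the appendices.

\section{Preliminaries}

\subsection{Setup of Notations}

All Ricci flows are smooth and live on closed connected manifolds. We write
$B_t$, $d_t$, $\Vol_t$ and $d\mu_t$ for balls, distance, volume and measure at time
$t$, and $\Box=\partial_t-\Delta$. The traceless Ricci tensor is $\Rico$. The
letters $C,c,C_k$ denote positive constants depending only on $m$ and $k$, unless
we say otherwise. If $(x,t,r)$ is admissible, then so is $(x,t,\rho)$ for
$\rho\leq r$, and the maximum principle gives
\begin{equation}\label{eq:lower}
R\geq-\frac{m}{2r^2}\quad\text{on all of $X$, at all times }\geq t-r^2.
\end{equation}

\begin{definition}
On a complete Riemannian manifold, the curvature radius with cap $w>0$ is
\[
r_w(x)=\sup\{\rho\leq w:\ |Rm|\leq\rho^{-2}\text{ on }B(x,\rho)\}.
\]
It is positive and $1$-Lipschitz.
\end{definition}

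\begin{definition}\label{def:regular}
A point $x$ of a complete Riemannian manifold is $s$-regular if:
\begin{itemize}
\item[(R1)] $|\nabla^kRm|(x)\leq C_k\,r_s(x)^{-2-k}$ for all $k\geq0$;
\item[(R2)] $a^{-m}\Vol B(x,a)\geq c\,b^{-m}\Vol B(x,b)$ for all $0<a\leq b\leq s$.
\end{itemize}
\end{definition}

The dimensional constants in this definition are those produced by
Corollary~\ref{cor:regular}. We also choose them so that every point of a complete
Ricci-flat manifold is $s$-regular for all $s$, which is possible by Shi's estimates
and volume comparison. An $s$-regular point is $s'$-regular for every $s'\leq s$.

\subsection{Ricci Flow}

Let $K(x,t;y,s)$ be the heat kernel of the flow, and let
$d\nu_{x,t;s}=K(x,t;\cdot,s)\,d\mu_s$. This is a probability measure. The pointed
Nash entropy is
\[
\mathcal N_s(x,t)=-\int_X\log K(x,t;\cdot,s)\,d\nu_{x,t;s}
-\frac m2\log\big(4\pi(t-s)\big)-\frac m2 .
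\]
The next theorem collects Proposition 5.2 and Theorems 5.9, 8.1 and 6.1 of
\cite{Ba20a}. None of them assumes noncollapsing.

\begin{theorem}[\textbf{Bamler}]\label{thm:bamler}
The function $\mathcal N_s(x,t)$ is nondecreasing in $s$. Suppose $s=t-r^2$ and
$R\geq-mr^{-2}$ on $X\times[s,t]$. Then:
\begin{enumerate}
\item At every time $t'\in(s,t]$,
\[
|\nabla\mathcal N_s|\leq\Big(\frac{m}{2(t'-s)}+\frac m{r^2}\Big)^{1/2},\qquad
-\frac{m}{2(t'-s)}\leq\Box\mathcal N_s\leq0 .
\]
\item $\Vol_tB_t(x,Ar)\leq C(m,A)\,e^{\mathcal N_s(x,t)}r^m$ for $A\geq1$.
\item If $R\leq r^{-2}$ on $B_t(x,r)\times[s,t]$, then
$\Vol_tB_t(x,r)\geq c\,e^{\mathcal N_s(x,t)}r^m$.
\end{enumerate}
\end{theorem}

The Ricci estimate in the following lemma goes back to \cite{Wa}; see also
\cite{BZ}. We include the proof to show that no volume bound enters.

\begin{lemma}[\textbf{Slow Change of Curvature}]\label{lem:slow}
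Suppose $|Rm|\leq\rho^{-2}$ and $|R|\leq\sigma$ on $B_t(x,\rho)\times[t-\rho^2,t]$.
Then at $(x,t)$,
\[
|\nabla^kRm|\leq C_k\rho^{-2-k},\qquad
|\nabla^kRic|\leq C_k\sqrt\sigma\,\rho^{-1-k},\qquad
\big|\partial_t|Rm|^2\big|\leq C\sqrt\sigma\,\rho^{-5}.
\]
\end{lemma}

\begin{proof}
Rescale so that $\rho=1$ and $t=0$. We may assume $\sigma\leq C$. The first bound
is Shi's local estimate \cite{Sh}. Pull the flow back by the exponential map of
$g(0)$ to a Euclidean ball of radius $c$. For times in $[-\frac12,0]$, the pulled
back metrics are uniformly equivalent to the Euclidean metric and have bounded
derivatives of all orders. Let $\phi\geq0$ be a fixed cutoff function that vanishes
near the parabolic boundary and equals $1$ near the point $(0,0)$. From
$\Box R=2|Ric|^2$ we get
\[
2\iint|Ric|^2\phi=\int R\phi\,\Big|_{t=0}
-\iint R\,(\partial_t\phi+\Delta\phi-R\phi)\leq C\sigma .
\]
The Ricci tensor solves a linear parabolic system whose coefficients have bounded
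derivatives. Interior estimates give $|\nabla^kRic|\leq C_k\sqrt\sigma$ at $(0,0)$.
The last bound follows from $\partial_tRm=\nabla^2Ric+Rm*Ric$, written
schematically.
\end{proof}

\subsection{Four-Manifolds and Ricci Flat Spaces}

For a compact smooth domain $Z$ in a Riemannian four-manifold, the
Chern--Gauss--Bonnet formula reads
\begin{equation}\label{eq:GB}
32\pi^2\chi(Z)=\int_Z\big(|Rm|^2-4|\Rico|^2\big)
+\int_{\partial Z}\big(16\det\II+Rm*\II\big).
\end{equation}
Here $\II$ is positive for a Euclidean ball, and $Rm*\II$ is a universal bilinear
expression.

\begin{lemma}[\textbf{Energy of ALE Spaces}]\label{lem:ALE}
A complete, nonflat, Ricci-flat four-manifold $N$ with Euclidean volume growth
satisfies $\int_N|Rm|^2\geq24\pi^2$.
\end{lemma}

\begin{proof}
We may assume that the energy is finite. By \cite{BKN}, $N$ is then ALE. It has
one end by the splitting theorem, and so does every connected finite cover of $N$.
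The end is modeled on $\R^4/\Gamma$, where $\Gamma$ acts freely on $S^3$. In
particular the end is orientable. So $N$ is orientable, since otherwise its
orientation cover would have two ends. Formula \eqref{eq:GB} gives
\[
\int_N|Rm|^2=32\pi^2\big(\chi(N)-|\Gamma|^{-1}\big),
\]
and $\Gamma$ is nontrivial by the rigidity in Bishop's theorem. The group
$\pi_1(N)$ is finite \cite{An90}. Hence $b_1=b_3=0$ and $\chi(N)=1+b_2$. If
$b_2\geq1$, the energy is at least $48\pi^2$. If $b_2=0$, then $S^3/\Gamma$ bounds a
rational homology ball, so the order of $H_1(S^3/\Gamma)$ is a perfect square. This
excludes $|\Gamma|=2,3$. Thus $|\Gamma|\geq4$ and the energy is at least $24\pi^2$.
\end{proof}

The following is the four-dimensional case of Theorem 1.1 of \cite{NT}. Orbifold
groups are allowed to contain reflections.

\begin{theorem}[\textbf{Naber--Tian}]\label{thm:NT}
Suppose complete pointed four-manifolds $(X_i,z_i)$ converge to $(\hat X,z)$ in the
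Gromov--Hausdorff topology, and each $|\nabla^kRm|$, $k\geq0$, is bounded on
$B(z_i,\rho)$ uniformly in $i$. Then $\hat X$ is a smooth Riemannian orbifold near
$z$.
\end{theorem}

\section{Pseudolocality}

\subsection{A Localizing Function}

We need a function that is Lipschitz in space and in time and that separates the
center of a ball from its boundary. We start with a variant of Lemma 3.1 of
\cite{BZ}.

\begin{lemma}\label{lem:heat}
Let $u$ solve $\Box u=0$ for $t>s$, with $1$-Lipschitz initial value at time $s$.
Then
\[
|\nabla u|\leq1,\qquad|\partial_tu|\leq2\Big(R+\frac{2m}{t-s}\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
By approximation we may assume that the initial value is smooth. We have
\[
\Box|\nabla u|^2=-2|\nabla^2u|^2,\qquad
\Box\Delta u=2\langle Ric,\nabla^2u\rangle,\qquad\Box R=2|Ric|^2 .
\]
The first equation gives $|\nabla u|\leq1$. For $\lambda>0$ and either sign, put
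\[
P=\pm\lambda\Delta u+\lambda^2(|\nabla u|^2-1)-R .
\]
Then $P\leq\pm\lambda\Delta u-R$, and
\[
\Box P\leq-\lambda^2|\nabla^2u|^2-|Ric|^2\leq-\frac1{2m}(\pm\lambda\Delta u-R)^2 .
\]
So $\Box P\leq-P^2/(2m)$ wherever $P>0$, and the maximum principle gives
$P\leq2m/(t-s)$. Hence
\[
|\Delta u|\leq\lambda^{-1}\Big(R+\frac{2m}{t-s}\Big)+\lambda .
\]
Now minimize over $\lambda$ at each point.
\end{proof}

\begin{lemma}[\textbf{Localizing Function}]\label{lem:local}
There are $\ell\in(0,\frac12)$ and $\Lambda>0$, depending only on $m$, with the
following property. Let $(x_0,0,1)$ be admissible, and put
$J=I\cap[-\ell^2/2,\ell^2/2]$. Then there are an open set $\Omega$ with
$x_0\in\Omega\subset B_0(x_0,\frac14)$, and a smooth function $\psi$ on $X\times J$,
such that
\[
\psi(x_0,0)=0,\qquad\psi(\cdot,0)\geq\ell\ \text{ on }\partial\Omega,
\]
\[
|\nabla\psi|\leq1\ \text{ on }X\times J,\qquad
|\partial_t\psi|\leq\Lambda\ \text{ on }\overline\Omega\times J .
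\]
\end{lemma}

\begin{proof}
We choose $\ell$ at the end; until then no constant depends on it. Put
$s=-\ell^2$, and let $u$ solve the heat equation with $u(\cdot,s)=d_s(x_0,\cdot)$.
Integrating Lemma~\ref{lem:heat} in time gives a constant $A=A(m)$ such that
\begin{equation}\label{eq:drift}
|u(y,0)-d_s(x_0,y)|\leq A\ell\qquad\text{for all }y\in B_0(x_0,1).
\end{equation}
In particular $u(x_0,0)\leq A\ell$. Define
\[
U=\{y\in B_0(x_0,\tfrac12):\ u(y,0)<(A+1)\ell\},
\]
and let $\Omega$ be the component of $U$ that contains $x_0$.

We compare the volumes of the balls $B_0(y,\ell)$ for $y\in U$. Write
$\mathcal N=\mathcal N_{-2\ell^2}$ and $\Theta=e^{\mathcal N(x_0,s)}$. Since
$|\nabla u|\leq1$, inequality \eqref{eq:drift} shows that each of these balls lies in
the set $B'=B_s(x_0,(2A+2)\ell)$. By \eqref{eq:lower} and
Theorem~\ref{thm:bamler}(2),
\[
\Vol_0B'\leq C\Vol_sB'\leq C\Theta\ell^m .
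\]
On the other hand, $u(y,0)=\int d_s(x_0,\cdot)\,d\nu_{y,0;s}$. So monotonicity and
Theorem~\ref{thm:bamler}(1) give, for $y\in U$,
\begin{align*}
\mathcal N_s(y,0)\geq\mathcal N(y,0)
&\geq\int\mathcal N(\cdot,s)\,d\nu_{y,0;s}-\frac m2\log2\\
&\geq\mathcal N(x_0,s)-\frac C\ell\,u(y,0)-C\ \geq\ \log\Theta-C .
\end{align*}
By Theorem~\ref{thm:bamler}(3), $\Vol_0B_0(y,\ell)\geq c\,\Theta\ell^m$. The unknown
factor $\Theta$ is the same in both estimates. Therefore at most $C$ of the balls
$B_0(y,\ell)$, $y\in U$, can be pairwise disjoint.

If $\Omega$ contains a point at $g(0)$-distance at least $2k\ell$ from $x_0$, then by
connectedness it contains points at distances $0,2\ell,\dots,2k\ell$. The
$\ell$-balls around these points are disjoint. Hence
$\Omega\subset B_0(x_0,C'\ell)$ with $C'=C'(m)$. Now fix $\ell<\frac12$ with
$C'\ell\leq\frac14$. Then $u(\cdot,0)=(A+1)\ell$ on $\partial\Omega$. The function
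$\psi=u-u(x_0,0)$ has the required properties by Lemma~\ref{lem:heat}, with
$\Lambda=2(1+4m\ell^{-2})^{1/2}$.
\end{proof}

\subsection{Pseudolocality in Both Time Directions}

\begin{proof}[Proof of Theorem~\ref{thm:pseudo}]
We may assume that $r=1$, $t_0=0$ and $I$ is compact. Let
$\ell,\Lambda,J,\Omega,\psi$ be given by Lemma~\ref{lem:local}. We have $|R|\leq m$
on $\overline\Omega\times J$. Put $h=\max\{|Rm|,1\}^{-1/2}$.

By Lemma~\ref{lem:slow}, there is $C_*=C_*(m)$ for which the following holds. If
$h(x,t)=\rho<1$, and if $|Rm|\leq4\rho^{-2}$ and $|R|\leq m$ on
$B_t(x,\rho/4)\times[t-\rho^2,t]$, then
\begin{equation}\label{eq:speed}
|\partial_th|(x,t)=\tfrac14\rho^5\big|\partial_t|Rm|^2\big|(x,t)\leq C_* .
\end{equation}
Put $L=C_*+\Lambda+1$, and choose $\eta=\eta(m)>0$ with
\[
3\eta<\ell,\qquad(\Lambda+L)\eta\leq\tfrac14,\qquad\eta/L+\eta^2\leq\ell^2/2 .
\]
We claim that
\[
F(x,t)=h(x,t)+\psi_+(x,t)+L|t|\ \geq\ \eta\qquad\text{on }\overline\Omega\times J .
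\]

Suppose instead that $F$ attains a minimum smaller than $\eta$ at $(x,t)$. Then
$\rho=h(x,t)<\eta$, $\psi(x,t)<\eta$ and $|t|<\eta/L$. Moreover $t\neq0$, because
$h(\cdot,0)=1$ on $\overline\Omega$. At time $t$ we have $\psi\geq\ell-\eta>2\eta$ on
$\partial\Omega$, while $\psi<2\eta$ on $B_t(x,\rho/4)$. So this ball lies in
$\Omega$. Also $[t-\rho^2,t]\subset J$. For
$(y,t')\in B_t(x,\rho/4)\times[t-\rho^2,t]$, the inequality $F(y,t')\geq F(x,t)$
gives
\[
h(y,t')\geq\rho-\frac\rho4-(\Lambda+L)\rho^2\geq\frac\rho2 .
\]
Hence \eqref{eq:speed} holds. Now keep $x$ fixed and move $t$ toward $0$. The upper
derivative of $F$ in this direction is at most $C_*+\Lambda-L=-1$. This contradicts
minimality and proves the claim.

Choose $\delta\leq\eta/2$ with $\delta+(\Lambda+L)\delta^2\leq\eta/2$. The ball
$B_0(x_0,\delta)$ does not meet $\partial\Omega$, so it lies in $\Omega$. On this
ball, for $|t|\leq\delta^2$, we have $\psi_++L|t|\leq\eta/2$. By the claim,
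$h\geq\eta/2\geq\delta$ there.
\end{proof}

\subsection{Energy Concentration}

From now on, when we work at a time $t$, we discard all later times.

\begin{corollary}[\textbf{Regularity of Time Slices}]\label{cor:regular}
If $(x,t,s)$ is admissible, then $x$ is $s$-regular for $g(t)$. If in addition
$|R|\leq\sigma$ on $B_t(x,s)\times[t-s^2,t]$, then
$|Ric|(x,t)\leq C\sqrt\sigma/r_s(x)$.
\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:pseudo} with radius $r_s(x)$, and then
Lemma~\ref{lem:slow}. This gives (R1) and the Ricci bound. For $a\leq b\leq s$,
Theorem~\ref{thm:bamler} gives
\[
a^{-m}\Vol B(x,a)\geq c\,e^{\mathcal N_{t-a^2}(x,t)}\geq c\,e^{\mathcal N_{t-b^2}(x,t)}
\geq c'\,b^{-m}\Vol B(x,b).\qedhere
\]
\end{proof}

\begin{lemma}[\textbf{Energy Concentration}]\label{lem:conc}
Let $A$ be a bounded Borel subset of a complete manifold, and let $A'$ be its open
$4w$-neighborhood. Suppose that all points of $A'$ are $8w$-regular, and let
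$0<\tau\leq w$. If $x\in A$ and $r_w(x)<\tau$, then
\begin{equation}\label{eq:conc}
\int_{B(x,4\tau)}|Rm|^{m/2}\geq c\,\tau^{-m}\Vol B(x,\tau).
\end{equation}
Consequently, with $E=\int_{A'}|Rm|^{m/2}$,
\begin{equation}\label{eq:weak}
\Vol\big(A\cap\{r_w<\tau\}\big)\leq C\tau^mE .
\end{equation}
If $m=4$, $V=\Vol A$ and $q\in\{2,3\}$, then
\begin{equation}\label{eq:Lq}
\int_Ar_w^{-q}\leq w^{-q}V+CV^{1-q/4}E^{q/4}.
\end{equation}
\end{lemma}

\begin{proof}
There is $y\in B(x,\tau)$ with $|Rm|(y)>\tau^{-2}$. Write $\rho=|Rm|(y)^{-1/2}$. If
$|Rm|>4\rho^{-2}$ at some point of $B(y,\rho)$, replace $y$ by that point and repeat.
The radius $\rho$ is at least halved at each step. So the process stops at a point
$y\in B(x,3\tau)$ with $\rho<\tau$ and $|Rm|\leq4\rho^{-2}$ on $B(y,\rho)$. By (R1),
$|\nabla Rm|\leq C\rho^{-3}$ on $B(y,\rho/2)$. Hence $|Rm|\geq\rho^{-2}/2$ on
$B(y,c\rho)$. By (R2), the energy of this ball is at least
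\[
c'\rho^{-m}\Vol B(y,c\rho)\geq c''\tau^{-m}\Vol B(y,4\tau)
\geq c''\tau^{-m}\Vol B(x,\tau).
\]
This proves \eqref{eq:conc}. For \eqref{eq:weak}, take a maximal
$8\tau$-separated subset $\{x_j\}$ of $A\cap\{r_w<\tau\}$. The balls $B(x_j,4\tau)$
are disjoint, the balls $B(x_j,8\tau)$ cover the set, and
$\Vol B(x_j,8\tau)\leq C\Vol B(x_j,\tau)$. Finally,
\[
\int_Ar_w^{-q}\leq w^{-q}V+\int_0^wq\tau^{-q-1}\min\{V,C\tau^4E\}\,d\tau ,
\]
which gives \eqref{eq:Lq}.
\end{proof}

\section{Refined Sequences}

In this section $m=4$. As in \cite{CW}, we isolate the sequences that arise by
blowing up. Our definition involves neither volume nor energy.

\begin{definition}
A sequence of pointed Ricci flows $\{(X_i^4,p_i,g_i(t)),\,-T_i\leq t\leq0\}$ with
$T_i\to\infty$ is called refined if $|Rm|(p_i,0)=1$ and, for every $s>0$:
\begin{enumerate}
\item $\sup|R|\to0$ on $B_0(p_i,s)\times[-s^2,0]$;
\item $|Rm|(\cdot,0)\leq4$ on $B_0(p_i,s)$ for all large $i$.
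\end{enumerate}
\end{definition}

We work at time $0$ throughout. By Corollary~\ref{cor:regular}, for each fixed $s$
all points of $B(p_i,s)$ are $s$-regular when $i$ is large, and $|Ric|\to0$
uniformly on $B(p_i,s)$.

\begin{theorem}[\textbf{Structure of the Deepest Bubble}]\label{thm:bubble}
Every refined sequence satisfies $\liminf\Vol B(p_i,1)>0$. A subsequence of
$(X_i,p_i,g_i(0))$ converges smoothly to a complete nonflat Ricci-flat manifold
$N$, and $\int_N|Rm|^2\geq24\pi^2$.
\end{theorem}

\subsection{Domains with Small Boundary Term}

\begin{proposition}[\textbf{Chopping}]\label{prop:chop}
Let $p$ be a point of a complete four-manifold, and let $0<w\leq a$. Suppose that all
points of $B(p,a+7w)$ are $8w$-regular. Let $V$ and $E$ be the volume and the energy
of this ball. Then there is a compact smooth domain $Z$ with
$B(p,a)\subset Z\subset B(p,a+3w)$ such that
\begin{equation}\label{eq:chop}
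\Big|32\pi^2\chi(Z)-\int_Z\big(|Rm|^2-4|\Rico|^2\big)\Big|
\leq C\Big(\frac V{w^4}+\Big(\frac V{w^4}\Big)^{1/4}E^{3/4}\Big).
\end{equation}
\end{proposition}

\begin{proof}
Write $r=r_w$ and $d=d(p,\cdot)$. For $b\in[a+w,a+2w]$, let
$\mathcal L_b=\{|d-b|\leq r\}$. A point $x$ belongs to $\mathcal L_b$ only for $b$
in an interval of length $2r(x)$. By Fubini's theorem, we can choose $b$ such that
\[
\int_{\mathcal L_b}r^{-4}\leq\frac2w\int_{\overline{B(p,a+3w)}}r^{-3}.
\]
Lemma~\ref{lem:domain} in the appendix gives a domain $Z$ between the two balls, with
$|\II|\leq C/r$ and $\int_{\partial Z}r^{-3}\leq C\int_{\mathcal L_b}r^{-4}$. The
boundary integrand in \eqref{eq:GB} is at most $Cr^{-3}$ in absolute value. Now use
\eqref{eq:Lq} with $q=3$.
\end{proof}

\subsection{The Deepest Bubble Does Not Collapse}

\begin{proposition}\label{prop:noncollapse}
Every refined sequence satisfies $\liminf\Vol B(p_i,1)>0$.
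\end{proposition}

\begin{proof}
Suppose that $v_i=\Vol B(p_i,1)\to0$ along a subsequence. By volume comparison and
the curvature bound, the volume and the energy of every fixed ball are $O(v_i)$. By
Helly's theorem, we may assume that the limits
\[
\theta(\rho)=\lim_{i\to\infty}\frac{\Vol B(p_i,\rho)}{v_i\rho^4},\qquad
\mathcal E(\rho)=\lim_{i\to\infty}\frac1{v_i}\int_{B(p_i,\rho)}|Rm|^2
\]
exist for all $\rho>0$. The function $\mathcal E$ is nondecreasing. The function
$\theta$ is nonincreasing, because $|Ric|\to0$. Since $|Rm|(p_i)=1$, properties (R1)
and (R2) give $\mathcal E(1)>0$. We reach a contradiction in four steps.

\medskip
\textit{Step 1. $\mathcal E(s)\leq C\theta(2s)$ for all $s>0$.}

Fix $s\leq a<a'\leq2s$, and apply Proposition~\ref{prop:chop} to $(X_i,p_i)$ with
$w=(a'-a)/7$. We obtain domains $Z_i$. Every term in \eqref{eq:chop} other than
$\chi(Z_i)$ is $O(v_i)$. As $\chi(Z_i)$ is an integer, it vanishes for large $i$. We
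can therefore divide \eqref{eq:chop} by $v_i$ and let $i\to\infty$. The Ricci term
disappears, and Young's inequality gives
\[
\mathcal E(a)\leq\frac12\mathcal E(a')+\frac{Cs^4\theta(2s)}{(a'-a)^4}.
\]
Iterate this along the radii $a_k=2s-(9/10)^ks$, $k\geq0$. Since $2(9/10)^4>1$ and
$\mathcal E(2s)<\infty$, we obtain the assertion.

\medskip
\textit{Step 2. At large scales the sequence is almost flat away from the center.}

By Step 1, $\theta(\infty)>0$ and $0<\mathcal E(\infty)<\infty$. Take
$s_j\to\infty$, and choose $i_j\to\infty$ sufficiently fast. Let $(Y_j,q_j)$ be
$(X_{i_j},p_{i_j})$ with the metric $s_j^{-2}g_{i_j}(0)$. Write $d=d(q_j,\cdot)$ and
$V_j=\Vol B(q_j,1)$. We can arrange the following.
\begin{itemize}
\item[(a)] $V_j\to0$, and $\Vol B(q_j,\rho)/V_j\to\rho^4$ for every $\rho>0$.
\item[(b)] $V_j^{-1}\int_{\{\alpha\leq d\leq4\}}|Rm|^2\to0$ for every $\alpha>0$.
\item[(c)] $V_j^{-1}\int_{B(q_j,1/2)}|Rm|^2\to\mathcal E(\infty)/\theta(\infty)>0$,
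and $V_j^{-1}\int_{B(q_j,2)}|Ric|^2\to0$.
\item[(d)] All points of $B(q_j,4)$ are $8$-regular.
\end{itemize}
By (R2), $\Vol B(x,\tau)\geq c\tau^4V_j$ whenever $d(x)\leq3$ and $\tau\leq1$. Fix
$\alpha\in(0,1)$. Comparing \eqref{eq:conc} with (b), we see that the curvature
radius with cap $\alpha/8$ equals $\alpha/8$ on $\{\alpha\leq d\leq3\}$ for large
$j$. By (R1), all derivatives of the curvature are uniformly bounded on such annuli.
Using (b) and the lower volume bound again, we conclude that
\begin{equation}\label{eq:flat}
|Rm|\to0\quad\text{uniformly on }\{\alpha\leq d\leq2\},\text{ for every }\alpha>0 .
\end{equation}

\medskip
\textit{Step 3. A smoothing of $f=d^2/2$ has Hessian close to $g$.}

Let $\frac14\leq d(x)\leq2$. On a minimizing geodesic from $q_j$ to $x$, let $x'$ be
the point with $d(x')=\alpha$. The function $\alpha+d(x',\cdot)$ touches $d$ from
above at $x$. We apply Hessian comparison along the segment from $x'$ to $x$, using
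\eqref{eq:flat}, and let $\alpha\to0$ slowly. This gives $\epsilon_j\to0$ such that
\[
\nabla^2f\leq(1+\epsilon_j)g\quad\text{on }\{\tfrac14<d<2\}
\]
in the barrier sense. So $\lambda_j=4(1+\epsilon_j)\,d\mu-\Delta f$ is a nonnegative
measure on this annulus. For $\phi\in C_c^\infty((\frac14,2))$, property (a) gives
\[
\frac1{V_j}\int\phi(d)\,\Delta f=-\frac1{V_j}\int\phi'(d)\,d\ d\mu
\longrightarrow-\int4\rho^4\phi'\,d\rho=4\int4\rho^3\phi\,d\rho .
\]
The right side is also the limit of $4V_j^{-1}\int\phi(d)\,d\mu$. Hence
$\lambda_j/V_j\to0$ on compact subannuli.

Take any points $x_j$ with $\frac12\leq d(x_j)\leq\frac32$, and pull everything back
by $\exp_{x_j}$ to the Euclidean ball of radius $3/100$. The metrics converge
smoothly to the Euclidean metric. The lifts of $f$ subconverge uniformly to a
function $f_\infty$ with $\nabla^2f_\infty\leq\mathrm{Id}$. By
Lemma~\ref{lem:mult}, the lifts of $\lambda_j$ tend to zero on the ball of radius
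$1/100$. So $\Delta f_\infty=4$ there, and this forces
$\nabla^2f_\infty=\mathrm{Id}$. The gradients of uniformly convergent, uniformly
semiconcave functions converge almost everywhere. Therefore the identity
$|\nabla f|^2=2f$ passes to $f_\infty$.

Let $f^\epsilon$ be the smoothing defined in \eqref{eq:smooth}, with
$\epsilon=10^{-3}$. Near the origin, its lifts converge smoothly to the Euclidean
mollification of $f_\infty$. This equals $f_\infty+c_\epsilon$, for a fixed constant
$c_\epsilon\in[0,\epsilon^2]$. Since the points $x_j$ were arbitrary, we obtain
\begin{equation}\label{eq:cone}
f^\epsilon-f\to c_\epsilon,\qquad|\nabla f^\epsilon|-d\to0,\qquad
|\nabla^2f^\epsilon-g|\to0,
\end{equation}
uniformly on $\{\frac12\leq d\leq\frac32\}$.

\medskip
\textit{Step 4. The Gauss--Bonnet formula fails.}

Put
\[
Z_j=B(q_j,\tfrac34)\cup\{\tfrac34\leq d\leq\tfrac54,\ f^\epsilon\leq\tfrac12\}.
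\]
By \eqref{eq:cone}, for large $j$ this is a smooth domain whose principal curvatures
lie in $[\frac12,2]$. By \eqref{eq:flat}, the boundary integrand in \eqref{eq:GB} is
positive and bounded. Apply the divergence theorem to $\phi(d)\nabla f^\epsilon$,
where $\phi$ vanishes on $[0,\frac12]$ and equals $1$ on $[\frac34,\infty)$. This
gives $\Area(\partial Z_j)\leq CV_j$. Together with (b) and (c), it shows that the
right side of \eqref{eq:GB} is $O(V_j)$. So $\chi(Z_j)=0$ for large $j$. But the
boundary term is positive, and by (c) so is the interior term. This is a
contradiction.
\end{proof}

\subsection{Energy of the Deepest Bubble}

\begin{proof}[Proof of Theorem~\ref{thm:bubble}]
By Proposition~\ref{prop:noncollapse} and (R1), a subsequence converges smoothly to a
complete pointed manifold $(N,p)$. It is Ricci-flat, and $|Rm|(p)=1$. We may assume
that its energy $E_N$ is finite. If $N$ has Euclidean volume growth, then
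Lemma~\ref{lem:ALE} applies.

Otherwise $s^{-4}\Vol B(p,s)\to0$ as $s\to\infty$; this includes the case of compact
$N$. Apply Proposition~\ref{prop:chop} to $N$ with $a=w=s$, and call the resulting
domain $Z_s$. The right side of \eqref{eq:chop} tends to zero. Hence
$32\pi^2\chi(Z_s)\to E_N$. So $E_N/(32\pi^2)$ is a positive integer, and
$E_N\geq32\pi^2$.
\end{proof}

\section{Space of Ricci Flows}

\subsection{Basic Estimates in Dimension Four}

\begin{proof}[Proof of Theorem~\ref{thm:eps}]
Every $x\in B_{t_0}(x_0,r/2)$ gives an admissible triple $(x,t_0,r/2)$. So it
suffices to bound the curvature at the center. If there were no such bound, we would
find admissible triples $(x_i,0,1)$ such that $B_0(x_i,1)$ has energy at most $E$ and
$|Rm|(x_i,0)\to\infty$.

Put $A_i=|Rm|(x_i,0)^{1/4}$. The point selection in the proof of
Lemma~\ref{lem:conc}, with all radii multiplied by $A_i$, gives points $p_i$ such
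that
\[
d_0(x_i,p_i)\leq2A_i^{-1},\qquad Q_i:=|Rm|(p_i,0)\geq|Rm|(x_i,0),
\]
and $|Rm|(\cdot,0)\leq4Q_i$ on $B_0(p_i,A_iQ_i^{-1/2})$. By admissibility and
\eqref{eq:lower}, the flows $Q_ig_i(t/Q_i)$ based at $p_i$ form a refined sequence.
Its limit has energy at most $E<24\pi^2$. This contradicts
Theorem~\ref{thm:bubble}.
\end{proof}

\begin{remark}\label{rem:sharp}
The threshold is optimal, even for static flows. Let $T^4=\mathbb H/\mathbb Z^4$, with
complex structure given by left multiplication by $\mathbf j$. Left multiplication by
$\mathbf i$ induces an antiholomorphic involution of the Kummer surface of $T^4$. It
has no fixed point off the exceptional curves, and it acts antipodally on each
exceptional curve that it preserves, such as the one over the origin. So it is free.
By uniqueness, it is an isometry of the Ricci-flat K\"ahler metrics in the classes
obtained from the flat class by giving all sixteen curves the same small area. As this
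area tends to zero, an Eguchi--Hanson bubble of energy $48\pi^2$ forms at each of the
sixteen points \cite{Do}. On the quotient, the curvature blows up at the image of the
origin, and the energy of a fixed small ball around it tends to $24\pi^2$.
\end{remark}

\begin{proposition}[\textbf{Curvature Outside Finitely Many Points}]\label{prop:finite}
Let $m=4$, and suppose that $(x,t,r_0)$ is admissible for every $x\in X$. Put
$E=\int_X|Rm|^2d\mu_t$. Then
\begin{equation}\label{eq:energy}
E\leq64\pi^2\chi(X)+Cr_0^{-4}\Vol_tX .
\end{equation}
For every $E_0\in(0,24\pi^2)$ there is a set $S\subset X$ of at most $E/E_0$ points
such that
\[
|Rm|(x,t)\leq C(E_0)\big(r_0^{-2}+d_t(x,S)^{-2}\big)\quad\text{for all }x\in X .
\]
\end{proposition}

\begin{proof}
Rescale so that $r_0=1$, and write $V=\Vol_tX$. By Corollary~\ref{cor:regular},
$|Ric|\leq C/r_w$ with $w=\frac18$. So \eqref{eq:GB} and \eqref{eq:Lq} give
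\[
E\leq32\pi^2\chi(X)+C\int_Xr_w^{-2}\leq32\pi^2\chi(X)+CV+CV^{1/2}E^{1/2}.
\]
This implies \eqref{eq:energy}.

Let $\rho(x)$ be the largest $\rho\leq1$ for which $B(x,\rho)$ has energy at most
$E_0$. The function $\rho$ is $1$-Lipschitz, and $|Rm|\leq K(E_0)\rho^{-2}$ by
Theorem~\ref{thm:eps}. If $\rho(x)<1$, the ball $B_x=B(x,\rho(x))$ has energy exactly
$E_0$. Choose $y_1,y_2,\dots$ successively, so that $y_k$ minimizes $\rho$ among the
points $x$ for which $\rho(x)<1$ and $B_x$ is disjoint from
$B_{y_1},\dots,B_{y_{k-1}}$. The process stops after at most $E/E_0$ steps. Let $S$ be
the set of chosen points. If $\rho(x)<1$, there is a first $k$ such that $B_x$ meets
$B_{y_k}$. Then $\rho(y_k)\leq\rho(x)$, so $d(x,S)\leq2\rho(x)$.
\end{proof}

\subsection{Weak Compactness}

\begin{proof}[Proof of Theorem~\ref{thm:compact}]
Put $r_0=(\sigma+2)^{-1/2}$. Every triple $(x,0,r_0)$ is admissible, so every point
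is $r_0$-regular for $g_i(0)$. Applying (R2) along chains of balls, we obtain
\begin{equation}\label{eq:chain}
\Vol B(z,\tau)\geq c(D)\,\tau^m\Vol B(x_i,D+1)
\quad\text{for }z\in B(x_i,D),\ \tau\leq r_0,
\end{equation}
where $c(D)$ also depends on $m$ and $\sigma$. Hence $B(x_i,D)$ has a $\tau$-net with
at most $C(D)\tau^{-m}$ points. Gromov's theorem gives the limit $\hat X$, and the
same count bounds its Hausdorff dimension.

The curvature radii with cap $r_0/8$ are $1$-Lipschitz. After passing to a further
subsequence, they converge to a function $\hat r$ on $\hat X$. Let $S=\{\hat r=0\}$.
By (R1), the curvature and all its derivatives are locally uniformly bounded away from
$S$.

Let $z\in S$ lie within distance less than $D$ of the base point, let $z_i\to z$, and
fix a small $\tau>0$. By \eqref{eq:conc} and \eqref{eq:chain}, the ball
$B(z_i,4\tau)$ has energy at least $c(D)\Vol B(x_i,1)$ for large $i$. This lower bound
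does not depend on $\tau$. Under the hypothesis of (1), it bounds the number of such
points $z$.

If $m=4$, Theorem~\ref{thm:eps} gives
$\liminf\int_{B(z_i,\tau)}|Rm|^2\geq24\pi^2$ for every $\tau\leq r_0$. So $S$ has at
most $E/(24\pi^2)$ points. Theorem~\ref{thm:NT} gives the orbifold structure of
$\hat X\setminus S$. The last assertion of (2) follows from \eqref{eq:energy}.
\end{proof}

\subsection{Immortal Solutions on Four-Manifolds}

\begin{proof}[Proof of Theorem~\ref{thm:long}]
We may assume $\sigma\geq0$. In this proof, constants may depend on the solution,
except for the final constant $K$. Define
\[
V(t)=t^{-2}\Vol_tX,\qquad H(t)=t^{-1}\int_XR\,d\mu_t,\qquad
D(t)=\int_X\Big|Ric+\frac g{2t}\Big|^2d\mu_t .
\]
We have $R\geq-2/t$. The evolution equations of $d\mu$ and $R$ give
\[
tV'=-\frac1t\int_X\Big(R+\frac2t\Big)\leq0,\qquad
tH'=2\int_X|\Rico|^2-\frac12\int_XR\Big(R+\frac2t\Big).
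\]
So $V$ and $H$ are bounded for $t\geq1$. Since
$D=\int|\Rico|^2+\frac14\int(R+2/t)^2$ and $R\leq\sigma/t$, we get
\[
D\leq\tfrac12tH'-\tfrac12(\sigma+1)\,tV' .
\]
Therefore
\begin{equation}\label{eq:finiteD}
\int_1^\infty D(t)\,\frac{dt}t<\infty .
\end{equation}

We now show that $D(t)\to0$ without passing to a subsequence. For $t\geq2$, put
$r_0=(t/(2\sigma+4))^{1/2}$. Every triple $(x,t,r_0)$ is admissible. By
\eqref{eq:energy}, the energy of $g(t)$ is bounded independently of $t$. Let $r$ be the
curvature radius of $g(t)$ with cap $r_0/8$, and fix $\gamma\in(0,\frac18)$.

By Corollary~\ref{cor:regular}, the integrand of $D(t)$ is at most $Cr_0^{-2}r^{-2}$.
By \eqref{eq:weak}, the set $\{r<\gamma r_0\}$ contributes at most $C\gamma^2$ to
$D(t)$. At the remaining points, Theorem~\ref{thm:pseudo} and Lemma~\ref{lem:slow} show
that the time derivative of the integrand is at most $C_\gamma t^{-3}$ in absolute
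value during the interval $[(1-c_\gamma)t,t]$. The volume forms at these times agree up
to a factor $2$ if $c_\gamma$ is small. Hence, for $0<\beta\leq c_\gamma$,
\[
D(t)\leq C\gamma^2+C_\gamma\beta+\frac2{\beta t}\int_{(1-\beta)t}^tD(t')\,dt' .
\]
Let $t\to\infty$, using \eqref{eq:finiteD}, then let $\beta\to0$, and then let
$\gamma\to0$. We obtain $D(t)\to0$. By \eqref{eq:GB},
$\int_X|Rm|^2\to32\pi^2\chi(X)$. In particular $\chi(X)\geq0$.

Choose $E_0<24\pi^2$, depending only on $\chi(X)$, such that
\[
32\pi^2\chi(X)/E_0<\lfloor\tfrac43\chi(X)\rfloor+1 .
\]
For large $t$, Proposition~\ref{prop:finite} provides a set $S_t$ of at most
$\frac43\chi(X)$ points, together with the stated curvature bound.
\end{proof}

\appendix

\section{Estimates on Local Covers}

Suppose that $|Rm|\leq\rho^{-2}$ and $|\nabla^kRm|\leq C_k\rho^{-2-k}$ on $B(x,\rho)$.
Then $\exp_x$ is a local diffeomorphism on the Euclidean ball of radius $\rho/2$. After
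rescaling to $\rho=1$, the pulled back metric is uniformly equivalent to the Euclidean
metric and has bounded derivatives of all orders. No injectivity radius bound is
needed.

Fix a smooth radial probability density $\zeta$ supported in the open unit ball of
$\R^m$. For a continuous function $f$, put
\begin{equation}\label{eq:smooth}
f^\epsilon(y)=\int_{T_yX}f(\exp_y\epsilon v)\,\zeta(v)\,dv .
\end{equation}
For $\epsilon\leq\rho/10$ and $y$ near $x$, lift the geodesics $\exp_y(t\epsilon v)$
through $\exp_x$, and use their endpoints as the variable of integration. This writes
the lift of $f^\epsilon$ as an integral of the lift of $f$ against a smooth kernel,
which is determined by the pulled back metric. In particular,
\[
|\nabla^kf^\epsilon|(x)\leq C_k\epsilon^{-k}\sup|f| .
\]
Moreover, if the pulled back metrics converge smoothly and the lifts of $f$ converge
uniformly, then the lifts of $f^\epsilon$ converge smoothly near the origin.

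\begin{lemma}\label{lem:mult}
Write $\tilde B(\rho)$ for the ball of radius $\rho$ in $T_xX$, with the pulled back
metric. Suppose that $\exp_x$ is a local diffeomorphism on $\tilde B(3\rho)$. Then the
lift $\tilde\lambda$ of a nonnegative measure $\lambda$ satisfies
\[
\tilde\lambda\big(\tilde B(\rho)\big)\leq
\Vol\tilde B(3\rho)\cdot\frac{\lambda(B(x,\rho))}{\Vol B(x,\rho)} .
\]
\end{lemma}

\begin{proof}
Suppose that $y\in B(x,\rho)$ has $n$ preimages in $\tilde B(\rho)$. Any
$y'\in B(x,\rho)$ is joined to $y$ by a curve of length less than $2\rho$. By the Gauss
lemma, the lifts of this curve starting at the $n$ preimages stay in $\tilde B(3\rho)$.
Their endpoints are distinct. Hence $n\Vol B(x,\rho)\leq\Vol\tilde B(3\rho)$. Now
integrate this bound on $n$ against $\lambda$.
\end{proof}

\section{Construction of Domains}

The following is a version of the chopping theorem of \cite{CG,CT}. It does not require
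the domain to be invariant under any local group action.

\begin{lemma}\label{lem:domain}
In the setting of Proposition~\ref{prop:chop}, let $b\in[a+w,a+2w]$, $r=r_w$ and
$d=d(p,\cdot)$. There is a compact smooth domain $Z$ such that
\[
\{d\leq b-r/10\}\subset Z\subset\{d\leq b+r/10\},
\]
\[
|\II|\leq C/r\ \text{ on }\partial Z,\qquad
\int_{\partial Z}r^{-3}\leq C\int_{\{|d-b|\leq r\}}r^{-4}.
\]
\end{lemma}

\begin{proof}
Put $\rho=r/100$. Choose a maximal family of points $x_j\in\overline{B(p,a+3w)}$ for
which the balls $B(x_j,\rho_j/3)$ are disjoint, where $\rho_j=\rho(x_j)$. Then the balls
$B_j=B(x_j,\rho_j)$ cover $\overline{B(p,a+3w)}$. If $2B_j$ meets $2B_k$, then $\rho_j$
and $\rho_k$ are comparable. By volume comparison at these scales, each $2B_j$ meets a
bounded number of the others. So the indices split into $n$ families, with $n$
universal, such that the balls $2B_j$ in each family are disjoint. By (R1) and
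\eqref{eq:smooth}, there are smooth functions $0\leq\phi_j\leq1$, supported in $2B_j$
and equal to $1$ on $B_j$, with $|\nabla^k\phi_j|\leq C_k\rho_j^{-k}$.

Consider functions of the form
\[
F=-\frac12+\sum_{d(x_j)\leq b}\phi_j+\sum_jc_j\phi_j,\qquad|c_j|\leq\frac1{5n}.
\]
They satisfy $|\nabla^kF|\leq C_kr^{-k}$, uniformly in the $c_j$. They are positive on
$\{d\leq b-r/10\}$ and negative on $\{d\geq b+r/10\}$.

We use the following form of Sard's theorem. For every $\gamma>0$ there is a universal
$\eta(\gamma)>0$ such that, for each such $F$ and each $j$, some $c\in[-\gamma,\gamma]$
satisfies
\[
|F+c|+r|\nabla F|\geq\eta(\gamma)\quad\text{on }B_j .
\]
Indeed, given a sequence of counterexamples, pull them back by the exponential map and
rescale to unit size. A subsequence converges smoothly on the closed unit ball. We get
a contradiction by choosing $-c$ to be a regular value of the limit.

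Start with all $c_j=0$, and treat the $n$ families in turn. At stage $k$, use this fact
to choose $|c_j|\leq\gamma_k$ for all $j$ in the $k$-th family. These choices do not
interact, since the supports are disjoint. Take $\gamma_1=1/(5n)$, and choose the later
$\gamma_k$ successively so small that all the stages after the $k$-th change
$|F|+r|\nabla F|$ by at most $\eta(\gamma_k)/2$. The final function satisfies
$r|\nabla F|\geq c$ on $\{F=0\}$. So $Z=\{F\geq0\}$ is a smooth domain with
$|\II|\leq C/r$.

The divergence theorem for $\phi_j\nabla F$ on $Z$ gives
\[
\Area(\partial Z\cap B_j)\leq C\rho_j\int_{\partial Z}\phi_j|\nabla F|
\leq C\rho_j^{-1}\Vol(2B_j).
\]
If $B_j$ meets $\partial Z$, then $2B_j\subset\{|d-b|\leq r\}$. Multiply by
$\rho_j^{-3}$ and sum over these $j$, using the bounded overlap.
\end{proof}

\end{document}
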